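\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\J}{\mathbb J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Optimal loss in twisted cohomological equations]{The optimal loss of derivatives in twisted cohomological equations for translation flows}
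\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Translation flows, twisted cohomological equation, twisted Kontsevich--Zorich cocycle, Oseledets theorem, Sobolev estimates}
\subjclass[2010]{37E35, 37A20, 37C10, 32G15}

\begin{document}

\begin{abstract}
We prove that on every translation surface, for almost every direction and twisting parameter, the twisted cohomological equation can be solved with a loss of $1+\epsilon$ derivatives throughout the Sobolev scale, and that $\epsilon=0$ is impossible. This lowers Forni's bound $3+\epsilon$ and confirms his conjecture, with no hypothesis on Lyapunov exponents. The main step is an Oseledets theorem for the twisted Kontsevich--Zorich cocycle which holds for every surface. In \emph{every} direction we obtain the loss $1+\epsilon$ at half-integer exponents, and an example shows that this cannot be extended to all exponents.
\end{abstract}

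\maketitle

\section{Introduction}

Forni \cite{F97} proved that, on any translation surface and in almost every direction, the cohomological equation can be solved with a finite loss of derivatives for data annihilated by finitely many invariant distributions. In \cite{F07} he bounded the Sobolev loss by $3+$ for all surfaces, and by $1+$ for surfaces which are typical for an $SL(2,\R)$-invariant measure with hyperbolic Kontsevich--Zorich (KZ) cocycle. Related results were obtained for interval exchanges by Marmi, Moussa and Yoccoz \cite{MMY}, \cite{MY}, and for self-similar flows by Faure, Gou\"ezel and Lanneau \cite{FGL}.

The twisted equation was solved in \cite[Theorem 1.1]{F20} with loss $3+$, on any surface, for almost all directions and twisting parameters. As far as we know this is still the best bound. Forni conjectured \cite[Remark 1.2]{F20} that the optimal loss is $1+$, and suggested that this might follow from hyperbolicity of the twisted cocycles of \cite{BS} and \cite{F19} (on their Lyapunov spectrum see also \cite{RS}). We prove the conjecture for all surfaces, without using hyperbolicity of these cocycles.

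\medskip
Let $(M,h)$ be a translation surface with horizontal and vertical vector fields $S$ and $T$, and put $S_\theta=(\cos\theta)S+(\sin\theta)T$ for $\theta\in\T$. Let $H^s_h(M)$ be the weighted Sobolev spaces used in \cite{F20}, with norms $|\cdot|_s$ (see \S\ref{sec:analysis}). For $\sigma\in\R$ we consider the equation
\begin{equation}\label{eq:CE}
(S_\theta+i\sigma)u=f
\end{equation}
in the sense of distributions off the zeros of $h$, and the space of twisted invariant distributions
\[
\cI^s_{\theta,\sigma}=\{D\in H^{-s}_h(M): D((S_\theta+i\sigma)v)=0\text{ for all }v\in H^\infty_h(M)\}.
\]
For $r,s\ge0$ we call \eqref{eq:CE} \emph{$(r,s)$-solvable} if it has a solution $u\in H^r_h(M)$ for every $f\in H^s_h(M)$ annihilated by $\cI^s_{\theta,\sigma}$.

\begin{theorem}\label{thm:main}
Let $(M,h)$ be any translation surface. For almost every $\theta\in\T$ and almost every $\sigma\in\R$:
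\begin{enumerate}
\item[(i)] For all $s>1$ and $0\le r<s-1$, equation \eqref{eq:CE} is $(r,s)$-solvable. The solution is unique in $L^2_h(M)$, and
\[
|u|_r\le C_{r,s}(\theta,\sigma)\,|f|_s\qquad\text{with }C_{r,s}(\theta,\sigma)<\infty .
\]
\item[(ii)] There is no $s\ge1$ for which \eqref{eq:CE} is $(s-1,s)$-solvable.
\end{enumerate}
\end{theorem}

It is natural to ask whether any directions have to be excluded. At half-integer exponents none do.

\begin{theorem}\label{thm:all}
Let $(M,h)$ be any translation surface and let $\theta$ be \emph{any} direction. For almost every $\sigma$, equation \eqref{eq:CE} is $(r,s)$-solvable, with the same estimate, whenever $0\le r<k-\frac12$ and $s>k+\frac12$ for some integer $k\ge1$. In particular this is so whenever $0\le r<s-2$.
\end{theorem}

For general exponents, exceptional directions exist.

\begin{theorem}\label{thm:example}
Let $(M,h)$ be the L-shaped surface of genus two made of three unit squares. There are $\lambda>0$ and a dense $G_\delta$ set of directions $\theta$ such that, for almost every $\sigma$, equation \eqref{eq:CE} is not $(r,s)$-solvable for any $r>0$ and $0\le s<1+\lambda$.
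\end{theorem}

\begin{remark}
The proof of Theorem~\ref{thm:main} does not control the growth of $C_{r,s}(\theta,\sigma)$ in $\sigma$. We therefore make no claim about the product flows and time-$\tau$ maps of \cite{F20}.
\end{remark}

The proof in \cite{F20} uses boundary values of Cauchy integrals. Our proof of Theorem~\ref{thm:main} uses renormalization. We show that the loss $1+$ follows from recurrence together with \emph{Lyapunov regularity} of the twisted cocycle, whatever its exponents may be. We then prove regularity on every surface (Theorem~\ref{thm:generic}). This is a twisted version of the theorem of Chaika and Eskin \cite{CE}. Their proof relies on Filip's theorem \cite{Fi16} on the continuity of invariant subbundles of the KZ cocycle, which does not cover twisted cohomology over a torus of characters. We replace it by a study of the commutant of the Hodge metrics along Teichm\"uller discs, combined with a Hopf argument.

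\medskip
Section~\ref{sec:analysis} reduces solvability to an a priori bound. Section~\ref{sec:hodge} concerns the twisted Hodge norm, and Section~\ref{sec:ergodic} contains the Birkhoff and Oseledets theorems. The three theorems above are proved in Section~\ref{sec:solutions}.

\section{Analysis on translation surfaces}\label{sec:analysis}

We recall some facts from \cite[\S\S2--3]{F97} and \cite[\S2]{F07}. Let $\Sigma$ be the set of zeros of $h$ (one marked point if the genus $g$ is one). We write $h=(a,b)$ with $a=\re h$ and $b=\im h$, so that $(S,T)$ is the frame dual to $(a,b)$. The space $L^2_h(M)=L^2(M,a\wedge b)$ has product $\ip{\cdot}{\cdot}$ and norm $|\cdot|_0$. Each $S_\theta$ is essentially skew-adjoint on $C_0^\infty(M\setminus\Sigma)$.

The space $H^\infty_h(M)$ consists of the smooth functions $v$ on $M\setminus\Sigma$ with all $S^iT^jv$ in $L^2_h(M)$. Let $\Delta\ge0$ be the Friedrichs extension of $-S^2-T^2$. Up to equivalence, the Sobolev norms are
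\[
|v|_\rho=|(1+\Delta)^{\rho/2}v|_0,\qquad |v|_{k+\rho}^2=\sum_{i+j\le k}|S^iT^jv|_\rho^2\qquad(0\le\rho\le1,\ k\in\N).
\]
The space $H^s_h(M)$ is the completion of $H^\infty_h(M)$, and $H^{-s}_h(M)$ is its dual. For $0\le\rho\le1$, $H^\rho_h(M)$ is the domain of $(1+\Delta)^{\rho/2}$, so these spaces interpolate between $L^2_h(M)$ and $H^1_h(M)$. It follows that
\begin{equation}\label{eq:interp}
|v|_{k+\rho}\lesssim|v|_k^{1-\rho}\,|v|_{k+1}^{\rho}.
\end{equation}
The space $H^1_h(M)$ is the usual $H^1(M)$. It embeds compactly in $L^2_h(M)$, the operators $S$ and $T$ are antisymmetric on it, and $\ip{Su}{Tv}=\ip{Tu}{Sv}$ for $u,v\in H^1_h(M)$.

The group $G=SL(2,\R)$ acts on $(a,b)$, regarded as a column vector. Replacing $h$ by $Ah$ with $A\in G$, or by a multiple of $h$, gives equivalent norms.

Let $C_{r,s}(\theta,\sigma)\in(0,\infty]$ be the best constant in the a priori bound
\begin{equation}\label{eq:apriori}
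|v|_r\le C\,|(S_\theta+i\sigma)v|_s,\qquad v\in H^\infty_h(M).
\end{equation}
It is lower semicontinuous in $(\theta,\sigma)$. Applying \eqref{eq:apriori} to the functions $S^iT^jv$, we get
\begin{equation}\label{eq:shift}
C_{r,s}<\infty\ \Longrightarrow\ C_{r+k,s+k}<\infty\qquad(k\in\N).
\end{equation}

\begin{lemma}\label{lem:HB}
Suppose that $-i\sigma$ is not an eigenvalue of $S_\theta$ on $L^2_h(M)$; for each $\theta$ this excludes only countably many $\sigma$. Then $L^2$ solutions of \eqref{eq:CE} are unique, and \eqref{eq:CE} is $(r,s)$-solvable if and only if $C_{r,s}(\theta,\sigma)<\infty$. In that case $|u|_r\le C_{r,s}(\theta,\sigma)|f|_s$.
\end{lemma}

\begin{proof}
Uniqueness follows from essential skew-adjointness. By the Hahn--Banach theorem, $f$ is annihilated by $\cI^s_{\theta,\sigma}$ if and only if $f=\lim(S_\theta+i\sigma)v_j$ in $H^s_h(M)$ for some $v_j\in H^\infty_h(M)$. If \eqref{eq:apriori} holds, then $v_j$ converges in $H^r_h(M)$ to a solution with the stated bound. Conversely, if the equation is $(r,s)$-solvable, the map $f\mapsto u$ has closed graph, and \eqref{eq:apriori} follows.
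\end{proof}

\section{The twisted Hodge norm}\label{sec:hodge}

For a $1$-form $\alpha=pa+qb$ with $p,q\in L^2_h(M)$, put $\|\alpha\|_h^2=|p|_0^2+|q|_0^2$ and $*\alpha=-qa+pb$. Let $\eta$ be a closed real $1$-form with bounded coefficients whose class in the torus
\[
\J=H^1(M,\R)/H^1(M,2\pi\Z)
\]
is not zero. The twisted differential $d_\eta v=dv+iv\eta$ is injective on $H^1_h(M)$. By the compact embedding, its range $\cE$ is closed and
\[
\kappa(h,\eta):=\sup_{v\neq0}\ |v|_0/\|d_\eta v\|_h<\infty .
\]
The space of square integrable $d_\eta$-closed forms is $\cZ=(*\cE)^\perp\supset\cE$. The quotient $H^1_\eta=\cZ/\cE$ is the first cohomology of the flat line bundle defined by $\eta$, and has dimension $d=2g-2$ (see \cite{F19}). Its quotient norm $\|\cdot\|_h$ is the \emph{Hodge norm}. The space of all forms is the orthogonal sum $\cE\oplus\cH\oplus*\cE$, where $\cH\cong H^1_\eta$ is the $*$-invariant space of harmonic forms.

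Replacing $h$ by $Ah$ changes the norms but not the spaces $\cE$ and $\cZ$. Clearly
\begin{equation}\label{eq:lip}
\|c\|_{Ah}\le\|A\|\,\|c\|_h,\qquad\kappa(Ah,\eta)\le\|A\|\,\kappa(h,\eta).
\end{equation}

Two forms $\eta$ with the same class in $\J$ give complexes which are conjugate by a unimodular function, unique up to a constant factor. Such factors affect neither norms, subspaces nor endomorphisms, so we also write $\eta$ for the class. The spaces $H^1_\eta$ form a vector bundle over $\J\setminus\{0\}$ which does not depend on the marked surface.

The Hodge norm and $\kappa$ are continuous in $(h,\eta)$ for $\eta\ne0$. Indeed, nearby marked surfaces are identified with $h$ by piecewise affine maps with bi-Lipschitz constants close to $1$, and the form $\eta$ can be chosen locally to depend affinely on its class. Then $d_\eta$ is a norm-continuous family of injective operators with closed range, so $\cE$ and $\cZ$ vary continuously.

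Let $K_1=\operatorname{diag}(1,-1)$ and $K_2=K_1*$, viewed as symmetric matrices acting on the coefficients $(p,q)$. Put $g^j_t=\exp(-tK_j)\in G$. The next lemma is a twisted form of the Kontsevich--Forni variational formulas \cite{F02}; for twisted first variations see \cite{F19}, \cite{FGLM}.

\begin{lemma}\label{lem:var}
Let $V=\bigwedge^kH^1_\eta$, and define $H_j(t)$ on $V$ by $\ip{\xi}{\xi'}_{g^j_th}=\ip{H_j(t)\xi}{\xi'}_h$. The derivatives $H_j'$, $H_j''$ at $t=0$ are bounded in terms of $k$ only. If $F\subset V$ is a subspace with orthogonal projection $P$, then
\begin{equation}\label{eq:lapl}
\sum_{j=1}^2\frac{d^2}{dt^2}\Big|_{t=0}\log\det\big(PH_j(t)|_F\big)=\sum_{j=1}^2\|(1-P)H_j'P\|_{\rm HS}^2 .
\end{equation}
For $k=1$, the operators $H_1'$ and $H_2'$ are traceless, anticommute, and have the same square.
\end{lemma}

\begin{proof}
First let $k=1$. Let $\Pi$ and $E$ be the orthogonal projections onto $\cH$ and $\cE$, and put $B_j=\Pi K_j\Pi$. We have $\|\alpha\|^2_{g^j_th}=\ip{e^{2tK_j}\alpha}{\alpha}_h$. Minimizing over a coset of $\cE$ gives a Schur complement. It is smooth in the group element, and since $K_j^2=1$,
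\[
H_j(t)=1+2tB_j+2t^2-4t^2\,\Pi K_jEK_j\Pi+O(t^3).
\]
The operator $*$ commutes with $\Pi$, anticommutes with $K_1$, and satisfies $*^2=-1$. Hence $B_2=B_1*=-{*}B_1$, which gives the last assertion. Also $K_2EK_2=K_1(*E*^{-1})K_1$, and $E+*E*^{-1}=1-\Pi$. Therefore $\sum_j\Pi K_jEK_j\Pi=1-B_1^2$, and
\begin{equation}\label{eq:harm}
H_1''+H_2''=(H_1')^2+(H_2')^2,
\end{equation}
both sides being $8B_1^2$.

Identity \eqref{eq:harm} says that $\sum_j(\log H_j)''(0)=0$. Since $\log\bigwedge^kH$ is linear in $\log H$, the identity and the bounds pass to all $k$. The left side of \eqref{eq:lapl} is $\sum_j\big(\tr PH_j''P-\tr(PH_j'P)^2\big)$, so \eqref{eq:lapl} follows from \eqref{eq:harm}.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $(h,\eta)$ range over a compact set on which $\eta\neq0$ in $\J$, with the forms $\eta$ smooth on $M\setminus\Sigma$. Every $c\in H^1_\eta$ has a smooth representative, vanishing near $\Sigma$, whose coefficients are $O(\|c\|_h)$ together with their covariant derivatives $(S+i\eta(S))^k(T+i\eta(T))^l$ of any fixed order. The same holds for real untwisted classes when $h$ ranges over a compact set.
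\end{lemma}

\begin{proof}
The statement is local in $(h,\eta)$ and independent of the choice of the form $\eta$. Take a finite good cover $(U_i)$ and a subordinate partition of unity $(\chi_i)$ which is locally constant near $\Sigma$. For all surfaces near a given one, we can do this with the same nerve and with uniformly bounded flat derivatives. Represent $c$ by a \v Cech cocycle $(c_{ij})$ with $d_\eta c_{ij}=0$. By continuity of the Hodge norm we may take $|c_{ij}|\lesssim\|c\|_h$. Up to sign, the form equal to $\sum_jc_{ij}\,d\chi_j$ on $U_i$ is the required representative.
\end{proof}

\section{Ergodic theory of the twisted cocycle}\label{sec:ergodic}

Normalize $h$ to have area one. We use the one-parameter subgroups
\[
g_t(a,b)=g^1_t(a,b)=(e^{-t}a,e^tb),\qquad n_\tau(a,b)=(a,b+\tau a).
\]
If $B\in G$ is upper triangular, then $g_tBg_{-t}$ converges to a diagonal matrix as $t\to+\infty$.

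By \cite{EM} and \cite{EMM}, the closure of $Gh$ is an affine invariant submanifold, and is the support of a $G$-invariant probability measure $\nu$ which is ergodic for $g_t$. Let $\tilde\cM$ be its preimage in the space of marked surfaces, with the points where several local branches meet removed. The removed set is closed, invariant and null, so it does not contain $h$. The mapping class group $\Gamma$ acts properly discontinuously on $\tilde\cM$.

In period coordinates $(a,b)$, the cone over $\tilde\cM$ is locally an open subset of $W\times W$ for a subspace $W\subset H^1(M,\Sigma;\R)$, and $\nu$ is in the Lebesgue class. Let $L\subset H^1(M,\R)$ be the smallest rational subspace containing the image of $W$. It is locally constant on $\tilde\cM$. We use three known results.
\begin{enumerate}
\item[(A)] For almost every rotation $R$, the forward $g_t$-orbit of $Rh$ is equidistributed for $\nu$ \cite[Theorem 1.1]{CE}.
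\item[(B)] The KZ exponents $\pm1$ of $\nu$ are simple \cite[Theorem 0.2]{F02}, and the additional exponents on relative cohomology are zero. So, at almost every $(a,b)$, a class $w\in H^1(M,\Sigma;\R)$ grows at a rate less than $1$ in forward time if $\int w\wedge b=0$, and in backward time if $\int w\wedge a=0$.
\item[(C)] The KZ cocycle has no zero exponent on $L$. Indeed, $L$ is the sum of the Galois conjugates of the image of $W$ \cite[Theorem 1.5]{Wr}, and none of them carries a zero exponent \cite[Corollary 1.3]{Fi17}.
\end{enumerate}

For $y\in\tilde\cM$ let $\T_y\subset\J$ be the image of $L$, a subtorus. Set
\[
\tilde\cX=\{(y,\eta):y\in\tilde\cM,\ \eta\in\T_y\},\qquad\cX=\tilde\cX/\Gamma,\qquad\cX^*=\{\eta\ne0\}\subset\cX.
\]
Bundles and sections over $\cX$ are understood as $\Gamma$-equivariant objects over $\tilde\cX$. Let $m$ be the probability measure on $\cX$ which projects to $\nu$ and is Haar measure on the fibers. It has full support, and $m(\cX^*)=1$. It is preserved by the action $A(y,\eta)=(Ay,\eta)$ of $G$ and by the flow $\Phi_\sigma(y,\eta)=(y,\eta+\sigma\re y)$. The flow $\Phi$ commutes with $n$, and
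\begin{equation}\label{eq:comm}
g_tn_\tau=n_{e^{2t}\tau}\,g_t,\qquad g_t\Phi_\sigma=\Phi_{e^t\sigma}\,g_t .
\end{equation}

For $x=(y,\eta)\in\cX^*$ we write $\|\cdot\|_x$ for the Hodge norm of $y$ on $H^1_\eta$ and on its exterior powers. The \emph{twisted cocycle} of \cite{F19} is the identity map from $(H^1_\eta,\|\cdot\|_x)$ to $(H^1_\eta,\|\cdot\|_{g_tx})$. We show below that $m$ is ergodic. Let $\lambda_1\ge\dots\ge\lambda_d$ be the Lyapunov exponents of the cocycle for $m$.

\begin{definition}
A point $x\in\cX^*$ is \emph{generic} if its forward $g_t$-orbit is equidistributed for $m$, and $H^1_\eta$ has a basis $c_1,\dots,c_d$ such that, as $t\to+\infty$,
\[
\frac1t\log\|c_i\|_{g_tx}\to\lambda_i,\qquad\frac1t\log\|c_1\wedge\dots\wedge c_d\|_{g_tx}\to\lambda_1+\dots+\lambda_d .
\]
\end{definition}

\begin{theorem}\label{thm:generic}
For every $h$, the point $n_\tau(h,\sigma\re h)$ is generic for almost every $(\tau,\sigma)\in\R^2$.
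\end{theorem}

\subsection{Equidistribution}
Part (i) of the next lemma is the argument of \cite[\S3]{CE}, and part (ii) is Mautner's lemma.

\begin{lemma}\label{lem:inv}
Let $g$ and $n$ be continuous flows on a locally compact separable metric space $Y$, with $g_tn_\tau=n_{e^{kt}\tau}g_t$ for some $k>0$.
\begin{enumerate}
\item[(i)] For every $y\in Y$ and almost every $\tau$, all weak-$*$ limits of $\frac1t\int_0^t\delta_{g_{t'}n_\tau y}\,dt'$ as $t\to\infty$ are invariant under both flows.
\item[(ii)] If a probability measure $\mu$ is invariant under both flows, then every $g$-invariant element of $L^2(\mu)$ is $n$-invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Invariance under $g$ is clear. Let $\phi\in C_c(Y)$ be real and Lipschitz along $n$; such functions are dense. Fix $c\in\mathbb Q$ and put
\[
\psi_t(\tau)=(\phi\circ n_c-\phi)(g_tn_\tau y)=\phi(g_tn_{\tau+ce^{-kt}}y)-\phi(g_tn_\tau y).
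\]
The function $\psi_t$ is bounded, has Lipschitz constant $O(e^{kt})$, and has a primitive of size $O(e^{-kt})$. Integration by parts on a bounded interval $I$ gives $\int_I\psi_t\psi_{t'}\,d\tau=O(e^{-k|t-t'|})$. So the square of the $L^2(I)$ norm of $\frac1t\int_0^t\psi_{t'}dt'$ is $O(1/t)$. These averages therefore tend to zero almost everywhere along $t=j^2$, and hence along all $t$. Countably many pairs $(\phi,c)$ suffice.

(ii) If $f$ is $g$-invariant, then $\|f\circ n_\tau-f\|=\|f\circ n_{e^{kt}\tau}-f\|$, which tends to $0$ as $t\to-\infty$.
\end{proof}

\begin{proposition}\label{prop:birk}
The measure $m$ is ergodic for $g_t$. For almost every $(\tau,\sigma)$, the forward orbit of $n_\tau(h,\sigma\re h)$ is equidistributed for $m$.
\end{proposition}

\begin{proof}
By minimality of $L$, no nonzero rational functional on $L$ vanishes on the image of $W$. So for $\nu$-almost every $y$ none vanishes on $\re y$, and $\Phi$ is uniquely ergodic on $\T_y$. Thus $m$ is the only $\Phi$-invariant measure projecting to $\nu$. By Lemma~\ref{lem:inv}(ii), a $g_t$-invariant function in $L^2(m)$ is $\Phi$-invariant. It then depends only on $y$, and so is constant.

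Each $n_\tau$ is an upper triangular matrix times a rotation. So by (A) the orbit of $n_\tau h$ is equidistributed for $\nu$, for almost every $\tau$. For such $\tau$, apply Lemma~\ref{lem:inv}(i) to the flow $\Phi$ and the point $(n_\tau h,0)$. For almost every $\sigma$, all limit measures of the orbit of $\Phi_\sigma(n_\tau h,0)=n_\tau(h,\sigma\re h)$ are $\Phi$-invariant. They project to $\nu$ because the fibers are compact, so they equal $m$.
\end{proof}

\subsection{Continuity of the fast subbundle}
Fix $1\le k\le d$. Let $V_x=\bigwedge^kH^1_\eta$, with top exponent $\Lambda=\lambda_1+\dots+\lambda_k$. For $\xi\in V_x$ put
\[
\chi(x,\xi)=\limsup_{t\to+\infty}\frac1t\log\|\xi\|_{g_tx}.
\]
Following the idea of Furstenberg and Kifer \cite{FK}, consider the measurable family of subspaces
\[
F(x)=\{\xi\in V_x:\chi(n_\tau x,\xi)<\Lambda\text{ for almost every }\tau\}.
\]
Given $A\in G$, for all but at most one $\tau$ we have $n_\tau A=Bn_{\tau'}$, where $B$ is upper triangular and $\tau\mapsto\tau'$ is a M\"obius map. By \eqref{eq:lip}, $F(Ax)=F(x)$ for \emph{all} $A$ and $x$. By the Oseledets theorem and Fubini's theorem, $F(x)\ne V_x$ almost everywhere. Let $\pi(x)$ be the orthogonal projection onto $F(x)^\perp$.

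Let $\cA(x)$ be the set of endomorphisms of $V_x$ whose adjoint for $\ip{\cdot}{\cdot}_{Ax}$ does not depend on $A\in G$. If $\ip{\cdot}{\cdot}_{Ax}=\ip{H_A\cdot}{\cdot}_x$, then $\cA(x)$ is the commutant of the self-adjoint operators $H_A$. So it is a unital $*$-algebra, and $\cA(Ax)=\cA(x)$. The operator norm of $Q\in\cA(x)$ is the same at all points $Ax$, because its square is the spectral radius of $Q^*Q$.

\begin{lemma}\label{lem:central}
For $m$-almost every $x$, $\pi(x)$ is a nonzero central projection of $\cA(x)$.
\end{lemma}

\begin{proof}
This is the mechanism by which harmonic metrics force semisimplicity; compare \cite{Co} and \cite{Fi16}. The logarithm of the Gram determinant of a fixed basis of $F(x)$, taken at $g^j_tx$, has first and second derivatives which are bounded measurable functions of the point $g^j_tx$. Since $m$ is invariant, the second derivative has integral zero. By \eqref{eq:lapl}, $H_1'$ and $H_2'$ preserve $F(x)$ almost everywhere.

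By Fubini's theorem and smoothness along orbits, for almost every $x$ this holds at every point of $Gx$. The orthogonal complement of $F(x)$ for $\ip{\cdot}{\cdot}_{Ax}$ then has zero derivative along $g^1$, $g^2$ and rotations. So it is independent of $A$, which means that $\pi(x)\in\cA(x)$. Every $Q\in\cA(x)$ has constant norm along the orbit, so $Q$ and $Q^*$ preserve $F(x)$. Hence $Q$ commutes with $\pi(x)$.
\end{proof}

Let $\cX_0\subset\cX^*$ be the set where $\dim\cA(x)$ is minimal, and let $\tilde\cX_0$ be its preimage in $\tilde\cX$.

\begin{lemma}\label{lem:cover}
The set $\cX_0$ is open, $G$-invariant and of full measure. The central projections of the algebras $\cA(x)$ form a covering space of $\tilde\cX_0$ with finite fibers, on which $G$ and $\Gamma$ act.
\end{lemma}

\begin{proof}
Work in a local orthonormal frame of $V$. Each $H_A$ is continuous in $x$, so if $x_j\to x$, all limits of elements of $\cA(x_j)$ lie in $\cA(x)$. Hence $\dim\cA$ is upper semicontinuous, $\cX_0$ is open, and $\cA(x)$ varies continuously on $\cX_0$. Full measure follows from ergodicity and full support.

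Let $p_0$ be a central projection at $x_0\in\tilde\cX_0$. Extend it to a continuous self-adjoint section of $\cA$. For $x$ near $x_0$, let $p(x)\in\cA(x)$ be the spectral projection of this section for $(\frac12,\infty)$. The idempotent map $Q\mapsto p(x)Q(1-p(x))$ of $\cA(x)$ is continuous in $x$ and vanishes at $x_0$, so it vanishes nearby. Thus $p(x)$ is central.

There are no other central projections near $x_0$, because limits of central projections are central, and distinct commuting orthogonal projections are at distance $1$.
\end{proof}

So $\pi$ is a measurable choice among finitely many continuous sheets. We now show that the choice is locally constant.

\begin{proposition}\label{prop:cont}
The section $\pi$ agrees almost everywhere with a continuous, $G$-invariant, nowhere zero field of projections $\bar\pi$ on $\cX_0$.
\end{proposition}

\begin{proof}
By Lusin's theorem there is a compact set $K\subset\tilde\cX_0$, whose image in $\cX$ has measure greater than $\frac12$, on which $\pi$ is central and continuous. Since $\Gamma$ acts properly discontinuously, $\pi$ is continuous on $\Gamma K$. Let $\cG$ be the set of $x=(y,\eta)\in\tilde\cX_0$ such that
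\begin{itemize}
\item $\pi(x)$ is a central projection of $\cA(x)$;
\item the forward and backward $g_t$-orbits of $x$ visit $\Gamma K$ with frequency greater than $\frac12$;
\item $y$ is Oseledets regular for the KZ cocycle and satisfies (B).
\end{itemize}
This set is $g_t$-invariant and has full measure.

Call a path $(x_z)_{0\le z\le1}$ in $\tilde\cX_0$ \emph{contracting} if the following holds for one of the two time directions. Whenever $t_j$ tends to infinity in that direction, $\gamma_j\in\Gamma$, and $\gamma_jg_{t_j}x_0$ converges in $\tilde\cX$, the points $\gamma_jg_{t_j}x_z$ converge to the same limit, uniformly in $z$.

\smallskip\noindent\emph{Claim.} If a contracting path has both ends in $\cG$, its lift starting at $\pi(x_0)$ ends at $\pi(x_1)$.

\smallskip
By the frequency condition there are times $t_j$, tending to infinity in the given direction, at which both ends lie in $\Gamma K$. Passing to a subsequence, choose $\gamma_j$ with $\gamma_jg_{t_j}x_0\to x_\infty\in K$. For large $j$ the translated path lies in an evenly covered neighborhood of $x_\infty$. By continuity on $\Gamma K$, the values of $\pi$ at its two ends lie on the sheet through $\pi(x_\infty)$. The claim follows by equivariance.

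\smallskip
Now take a box $U=B_1\times B_2\times D$ with convex open factors in the coordinates $(a,b,\eta)$, over which the covering is trivial. Here $(a,b)$ stands for the proportional surface of area one. For $x\in\cG\cap U$ let $J(x)$ be the index of the sheet containing $\pi(x)$. We show that $J(x)=J(x')$ for $x,x'\in\cG\cap U$ in two cases.

Suppose first that $x=(a,b,\eta)$ and $x'=(a',b,\eta)$. Put $a_z=(1-z)a+za'$. A positive multiple of $a_z$ has the form $a+w_z$ with $\int w_z\wedge b=0$, and $x_z=(a+w_z,b,\eta)$ lies on the $g_t$-orbit of $(a_z,b,\eta)$. The periods of $g_tx_z$ and $g_tx$ differ by $(e^{-t}w_z,0)$. By (B), and because the period map is a local homeomorphism, the path $(x_z)$ is contracting. The claim and $g_t$-equivariance give $J(x)=J(x')$. The same argument in backward time applies when only $b$ changes.

Suppose next that $x=(y,\eta)$ and $x'=(y,\eta+w)$, with $w$ in the stable or the unstable Oseledets subspace of $L$ at $y$. The segment joining them is contracting, so again $J(x)=J(x')$.

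By (C) these two subspaces span $L$. Hence $J(y,\cdot)$ is almost everywhere constant on $D$ for almost every $y$. Together with the first case and Fubini's theorem, this shows that $J$ is almost everywhere constant on $U$.

Thus $\pi$ has a continuous version on each box. Since $m$ has full support, these versions glue to a continuous field $\bar\pi$, which inherits invariance and nonvanishing from $\pi$.
\end{proof}

\subsection{Lyapunov regularity}
\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Fix $k$, and let $f_t(x)$ be the logarithm of the norm of the time-$t$ cocycle on $V_x$. We prove that
\begin{equation}\label{eq:limit}
f_t\big(n_\tau(h,\sigma\re h)\big)/t\to\Lambda\qquad\text{for almost every }(\tau,\sigma).
\end{equation}

Each $f_l$ is bounded and continuous on $\cX^*$. By subadditivity,
\[
f_t(x)\le\frac1l\int_0^tf_l(g_{t'}x)\,dt'+O(l).
\]
Since $\frac1l\int f_l\,dm\to\Lambda$, we get $\limsup f_t(x)/t\le\Lambda$ for every $x$ with equidistributed orbit.

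For the lower bound, let $x=(h,\sigma\re h)$ be such that $n_\tau x$ has equidistributed orbit for almost every $\tau$. By Proposition~\ref{prop:birk}, almost every $\sigma$ qualifies. Then $Gx$ meets the open invariant set $\cX_0$, so $x\in\cX_0$. Let $Y\to\cX_0$ be the projective bundle of the range of $\bar\pi$. It has compact fibers and a continuous $G$-action. Choose $\xi\neq0$ in the range of $\bar\pi(x)$.

By Lemma~\ref{lem:inv}(i), for almost every $\tau$, each limit measure $\mu$ of the orbit of $n_\tau(x,[\xi])$ is invariant under $g$ and $n$. It is a probability measure projecting to $m$. The function $\ell(x',[\xi'])=\log(\|\xi'\|_{g_1x'}/\|\xi'\|_{x'})$ is bounded and continuous on $Y$. So every limit point of $\frac1t\log\|\xi\|_{g_tn_\tau x}$ equals $\int\ell\,d\mu$ for some such $\mu$, and $\int\ell\,d\mu=\int\chi\,d\mu$ by Birkhoff's theorem.

The set $\{\chi<\Lambda\}\subset Y$ is $g$-invariant, so by Lemma~\ref{lem:inv}(ii) it is $n$-invariant modulo $\mu$-null sets. By Fubini's theorem, $\mu$-almost every point $(x',[\xi'])$ of this set has $\xi'\in F(x')$. But the range of $\bar\pi(x')$ is $F(x')^\perp$ for $m$-almost every $x'$. The set is therefore null, and $\int\chi\,d\mu\ge\Lambda$. This proves \eqref{eq:limit}.

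Finally we use the deterministic part of the Oseledets theorem \cite[Proposition 1.3]{Ru}. It states that, for products of a bounded sequence of matrices, if the norm of the $k$-th exterior power has growth rate $\lambda_1+\dots+\lambda_k$ for every $k$, then there is a basis whose vectors have growth rates $\lambda_1,\dots,\lambda_d$. Together with \eqref{eq:limit} and Proposition~\ref{prop:birk}, this proves the theorem.
\end{proof}

\section{Solutions of the twisted cohomological equation}\label{sec:solutions}

\subsection{Smooth solutions}\label{ss:smooth}
In this subsection and the next, $x=(y,\eta)$ is a generic point with $y=(a,b)$ and $\eta=\sigma a$. The frame $(S,T)$ and the Sobolev norms are those of $y$. Put $X=S+i\sigma$ and $\|\cdot\|_t=\|\cdot\|_{g_tx}$. Then
\[
d_\eta v=(Xv)a+(Tv)b,\qquad\|pa+qb\|_t^2=e^{2t}|p|_0^2+e^{-2t}|q|_0^2 .
\]
We write $A_n\lessapprox B_n$ if for every $\epsilon>0$ we have $A_n\le C_\epsilon e^{\epsilon n}B_n$ for all $n\in\N$. The constant may depend on $x$ and on the exponents involved, but not on the functions or classes being estimated.

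\begin{lemma}\label{lem:tempered}
We have $\kappa(g_nx)\lessapprox1$. For $c=\sum z_ic_i\in H^1_\eta$,
\[
\max_i|z_i|e^{\lambda_in}\lessapprox\|c\|_n\lessapprox\max_i|z_i|e^{\lambda_in}.
\]
\end{lemma}

\begin{proof}
Take a compact subset of $\cX^*$ whose interior has measure greater than $1-\epsilon$. For large $n$ the orbit visits it at some time in $[(1-\epsilon)n,n]$. So $\kappa(g_nx)\le C_\epsilon e^{\epsilon n}$ by \eqref{eq:lip}. The upper bound for $\|c\|_n$ is clear. The lower bound follows from $|z_i|\,\|c_1\wedge\dots\wedge c_d\|_n\le\|c\|_n\prod_{j\ne i}\|c_j\|_n$.
\end{proof}

For $\alpha=pa+qb$ with $p,q\in H^1_y(M)$, put $\curl\alpha=Xq-Tp$. If $*_t$ is the Hodge star of $g_ty$, then for $w\in H^1_y(M)$,
\[
\ip{\alpha}{*_td_\eta w}_t=\ip{q}{Xw}-\ip{p}{Tw}=-\ip{\curl\alpha}{w}.
\]
Since $\cZ$ is the orthogonal complement of $*_t\cE$ at time $t$, it follows that
\begin{equation}\label{eq:curl}
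\operatorname{dist}_t(\alpha,\cZ)\le\kappa(g_tx)\,|\curl\alpha|_0 .
\end{equation}

The next lemma turns almost closed forms into exact ones. As in \cite{MMY} and \cite{F07}, slow components are summed from the past and fast ones from the future.

\begin{lemma}\label{lem:correct}
Let $\beta\in\R$, $K>0$ and $v\in H^1_y(M)$. Let $(\alpha_n)_{n\ge0}$ be forms with coefficients in $H^1_y(M)$, equal to $d_\eta v$ for all large $n$, such that
\[
\|\alpha_0\|_0\le K,\qquad\|\alpha_{n+1}-\alpha_n\|_n+|\curl\alpha_n|_0\le Ke^{\beta n}.
\]
Then there are $u_n\in H^1_y(M)$, equal to $v$ for all large $n$, with $|u_0|_1\lesssim K$ and
\[
\|\alpha_n-d_\eta u_n\|_n+|u_{n+1}-u_n|_0+e^{-n}|u_{n+1}-u_n|_1\lessapprox Ke^{\beta n}.
\]
\end{lemma}

\begin{proof}
Let $\zeta_n$ and $d_\eta u_n$ be the orthogonal projections of $\alpha_n$ onto $\cZ$ and $\cE$ at time $n$. For large $n$ we have $u_n=v$ and $[\zeta_n]=0$. Also $\|d_\eta u_0\|_0\le K$, so $|u_0|_1\lesssim K$.

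By \eqref{eq:curl} and Lemma~\ref{lem:tempered}, $\|\alpha_n-\zeta_n\|_n\lessapprox Ke^{\beta n}$. Hence $\|\zeta_{n+1}-\zeta_n\|_n\lessapprox Ke^{\beta n}$. Writing $[\zeta_n]=\sum_iz_i^nc_i$, we obtain
\[
|z_i^0|\lesssim K,\qquad|z_i^{n+1}-z_i^n|\lessapprox Ke^{(\beta-\lambda_i)n}.
\]
If $\lambda_i\le\beta$, sum these increments from $0$ to $n-1$. If $\lambda_i>\beta$, sum them from $n$ to infinity, using that $z_i^n$ is eventually zero. In both cases $|z_i^n|\lessapprox Ke^{(\beta-\lambda_i)n}$. Therefore
\[
\|\zeta_n-d_\eta u_n\|_n=\|[\zeta_n]\|_n\lessapprox Ke^{\beta n},
\]
which gives the bound on $\alpha_n-d_\eta u_n$.

It follows that $w=u_{n+1}-u_n$ satisfies $\|d_\eta w\|_n\lessapprox Ke^{\beta n}$. To conclude, use $|w|_0\le\kappa(g_nx)\|d_\eta w\|_n$ and $|w|_1\lesssim|w|_0+e^n\|d_\eta w\|_n$.
\end{proof}

\begin{proposition}\label{prop:apriori}
If $0\le r<\rho<1$, then $|v|_r\lesssim|Xv|_{1+\rho}$ for all $v\in H^\infty_y(M)$.
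\end{proposition}

\begin{proof}
Let $f=Xv$ and $F=Tf=X(Tv)$, and take any $K>|f|_{1+\rho}$. We apply Lemma~\ref{lem:correct} first to $Tv$ and then to $v$.

Let $F_n$ be the spectral projection of $F$ for $1+\Delta\le e^{2n}$. Then
\[
|F-F_n|_0\lesssim Ke^{-\rho n},\qquad|F_n|_1\lesssim Ke^{(1-\rho)n}.
\]
Choose $n_0\ge1$ with $e^{-n_0}|T^2v|_0\le K$. Put $\alpha_n=F_na$ for $n<n_0$, and $\alpha_n=d_\eta(Tv)=Fa+(T^2v)b$ for $n\ge n_0$. The hypotheses of the lemma hold with $\beta=1-\rho$ and a fixed multiple of $K$. We obtain functions $w_n$, equal to $Tv$ for large $n$, with
\[
|w_0|_0\lesssim K,\qquad|w_{n+1}-w_n|_0\lessapprox Ke^{(1-\rho)n},\qquad|F-Xw_n|_0\lessapprox Ke^{-\rho n}.
\]
The last bound comes from the first coefficient of $\alpha_n-d_\eta w_n$.

Now put $\alpha_n'=fa+w_nb$. This equals $d_\eta v$ for large $n$, and
\[
\|\alpha'_{n+1}-\alpha'_n\|_n=e^{-n}|w_{n+1}-w_n|_0,\qquad\curl\alpha_n'=Xw_n-F .
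\]
So for every $\epsilon>0$ the lemma applies with $\beta=-\rho+\epsilon$ and with $C_\epsilon K$ in place of $K$. It gives functions $u_n$, equal to $v$ for large $n$, with $|u_0|_1\lesssim K$ and, by \eqref{eq:interp},
\[
|u_{n+1}-u_n|_r\lesssim Ke^{(r-\rho+2\epsilon)n}.
\]
Taking $2\epsilon<\rho-r$ and summing over $n$, we get $|v|_r\lesssim K$.
\end{proof}

\subsection{The endpoint}
\begin{proposition}\label{prop:endpoint}
For every $s\ge1$, the ratio $|v|_{s-1}/|Xv|_s$ is unbounded on $H^\infty_y(M)$.
\end{proposition}

\begin{proof}
The forward orbit of $x$ accumulates at every point of $\cX$. Choose $t_j\to\infty$ such that $g_{t_j}x$ converges to a point of the form $(y_*,\im y_*)$, and write $N=e^{t_j}$. In $\J$ we then have $\eta=Nb+\xi_j$, where $\xi_j$ is a real class whose Hodge norm on $g_{t_j}y$ tends to zero. By Lemma~\ref{lem:smooth} we can represent it by a form $\xi_j=p_jN^{-1}a+q_jNb$ vanishing near $\Sigma$, where $S^kT^lp_j$ and $S^kT^lq_j$ are $o(N^{l-k})$ uniformly on $M$.

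The unimodular function $v_j=\exp\big(i\int(Nb+\xi_j-\eta)\big)$ is well defined, and
\[
Xv_j=iN^{-1}p_jv_j,\qquad Tv_j=iN(1+q_j)v_j .
\]
Hence $v_j\in H^\infty_y(M)$, and for every $k\in\N$,
\[
|v_j|_k=O(N^k),\qquad|T^kv_j|_0=(1+o(1))N^k,\qquad|Xv_j|_k=o(N^{k-1}).
\]
By \eqref{eq:interp}, $|Xv_j|_s=o(N^{s-1})$.

Write $s-1=k+\rho$ with $0\le\rho<1$, and put $w=T^kv_j$. H\"older's inequality for the spectral measure of $\Delta$ gives
\[
|w|_1^{2-\rho}\le|w|_\rho\,|(1+\Delta)w|_0^{1-\rho}.
\]
Since $|w|_1\gtrsim N^{k+1}$ and $|(1+\Delta)w|_0\lesssim N^{k+2}$, we get $|v_j|_{s-1}\gtrsim|w|_\rho\gtrsim N^{s-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The surface $n_\tau h$ has real part $\re h$ and frame $(S-\tau T,T)$, where $(S,T)$ is the frame of $h$. By Theorem~\ref{thm:generic}, Propositions~\ref{prop:apriori} and~\ref{prop:endpoint} apply to $X=S-\tau T+i\sigma'$ for almost every $(\tau,\sigma')$. We have
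\[
S_\theta+i\sigma=(\cos\theta)(S-\tau T+i\sigma'),\qquad\tau=-\tan\theta,\quad\sigma'=\sigma/\cos\theta,
\]
and this change of variables preserves null sets. Using \eqref{eq:shift}, we conclude that for almost every $(\theta,\sigma)$ we have $C_{r,s}<\infty$ whenever $0\le r<s-1$, and $C_{s-1,s}=\infty$ for all $s\ge1$. Lemma~\ref{lem:HB} completes the proof.
\end{proof}

\subsection{Arbitrary directions}
Here, as in \cite{F97} and \cite{F20}, we use boundary values of a resolvent, but with $\sigma$ as the spectral parameter. We need the theorem of Birman and Entina \cite{BE}, \cite[Theorem 6.1.9]{Ya}: if $H$ is self-adjoint and $Q$ is Hilbert--Schmidt, then for almost every $\sigma$ the operators $Q(H-\sigma\pm i\delta)^{-1}Q^*$ converge in norm as $\delta\to0^+$.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
We may take $\theta=0$. Fix $\rho\in(\frac12,1)$ and put $X=S+i\sigma$. Using the decomposition into cylinders and minimal components, tile $M$ by finitely many rectangles $R=(0,l)\times(0,l')$ with horizontal and vertical sides. For $w\in L^2_h(M)$, let $\mathsf c_nw,\mathsf s_nw\in L^2(0,l)$ be the $n$-th normalized cosine and sine coefficients of $w|_R$ in the vertical variable. Define
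\[
Qw=\big((1+n)^{-\rho}\mathsf c_nw,\ (1+n)^{-\rho}\mathsf s_nw\big)_{R,n}.
\]

Let $E$ be the spectral projection of $iS$ for a bounded open interval $I$. The operators $\mathsf c_nE$ and $\mathsf s_nE$ map into $H^1(0,l)$ with bounds independent of $n$, and the embedding $H^1(0,l)\subset L^2(0,l)$ is Hilbert--Schmidt. Since $2\rho>1$, the operator $QE$ is Hilbert--Schmidt. For $\sigma\in I$, the operators $(1-E)(X+\delta)^{-1}$ stay bounded as $\delta\to0^+$. So for almost every $\sigma$ the operators $Q(X+\delta)^{-1}Q^*$ stay bounded. Fix such a $\sigma$ for which $X$ is injective.

By interpolation between the exponents $0$ and $1$,
\[
\sum_{R,n}(1+n)^{2\rho}\|\mathsf c_nF\|^2\lesssim|F|_\rho^2 .
\]
So every $F\in H^\rho_h(M)$ can be written as $Q^*\gamma$ with $\|\gamma\|\lesssim|F|_\rho$. For $w\in H^\infty_h(M)$, the spectral theorem gives $w=\lim_{\delta\to0^+}(X+\delta)^{-1}Xw$. Hence $\|Qw\|\lesssim|Xw|_\rho$.

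Apply this to $w=v$ and to $w=Tv$. Since $\mathsf s_n(Tv)=-(\pi n/l')\,\mathsf c_nv$, we obtain
\[
\sum_{R,n}(1+n)^{2-2\rho}\|\mathsf c_nv\|^2\lesssim|Xv|_{1+\rho}^2 .
\]
This bounds $|v|_0$, and therefore also $|Sv|_0\le|Xv|_0+|\sigma||v|_0$. So it bounds the norm of each $v|_R$ in $H^{1-\rho}(R)$.

Since $1-\rho<\frac12$, the space $H^{1-\rho}(R)$ is the interpolation space of that order between $L^2(R)$ and $H^1_0(R)$ (apply \cite[Chap.~1, \S11]{LM} in each variable). Extension by zero is thus bounded from $H^{1-\rho}(R)$ to $H^{1-\rho}_h(M)$. We conclude that $C_{1-\rho,1+\rho}(0,\sigma)<\infty$.

Now let $\rho\to\frac12$ along a sequence, and apply \eqref{eq:shift} and Lemma~\ref{lem:HB}. For the last assertion of the theorem, take the integer $k\in(r+\frac12,r+\frac32]$.
\end{proof}

\subsection{Exceptional directions}
Let $h$ be the surface of Theorem~\ref{thm:example}; the normalization of the area plays no role. Here $d=2$. Since $H_1'$ is traceless, the twisted exponents are $\pm\lambda$ for some $\lambda\ge0$.

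\begin{lemma}
We have $\lambda>0$.
\end{lemma}

\begin{proof}
We argue as in the proof of the Kontsevich--Forni formula \cite{F02}. By Lemma~\ref{lem:var} there is $\beta=\beta(x)\ge0$ with $(t_1H_1'+t_2H_2')^2=(t_1^2+t_2^2)\beta^2$ for real $t_1,t_2$. So a unit vector $c$ satisfies $\sum_j\|H_j'c\|^2=2\beta^2$ and $\sum_j\ip{H_j'c}{c}^2\le\beta^2$. By \eqref{eq:lapl}, the function $A\mapsto\log\|c\|^2_{Ax}$ on the hyperbolic plane $SO(2)\backslash G$ has Laplacian at least $\beta(Ax)^2$.

By Green's formula, for $t\ge1$ the derivative of its mean over the circle of radius $t$ is at least a fixed multiple of the mean of $\beta^2$ over the enclosed disc. Integrating in $t$ and then against the invariant measure $m$, we get $\lambda\gtrsim\int\beta^2dm$. So if $\lambda=0$, the Hodge norm is constant along almost every $G$-orbit in $\cX^*$, and by continuity along every orbit.

To exclude this, take $\eta=\pi a$. Its holonomy is trivial on the horizontal cylinder of circumference $2$, and is $-1$ on the cylinder of circumference $1$. In flat coordinates $(z_1,z_2)$ on the long cylinder let $\omega=e^{-i\pi z_1}d\phi(z_2)$, where $\phi$ rises from $0$ to $1$ across the middle third. Then $d_\eta\omega=0$ and $\|\omega\|_{g_th}\to0$.

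It remains to see that $\omega$ is not exact. Suppose $\omega=d_\eta u$. The complement of the middle third is connected and has nontrivial holonomy, so $u=0$ there. But $u=e^{-i\pi z_1}(\phi+\mathrm{const})$ on the long cylinder, and this cannot vanish at both ends.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Fix $0<r<1$ and $1\le s<1+\lambda$. Choose a rational direction and rotate $h=(a,b)$ to make it horizontal. The surface is then a union of horizontal cylinders with commensurable moduli. So for all integer multiples $N$ of some $N_0>0$, the marked surface $y_N=(a+Nb,b)$ differs from $h$ by Dehn twists in these cylinders. Let $I$ be a compact set of $\sigma$ for which $\eta=\sigma a$ has nontrivial holonomy on every cylinder. The constants below are uniform in $N$ and in $\sigma\in I$.

\smallskip\noindent\emph{Step 1: comparison of $h$ and $y_N$.}
The twists preserve the core curves, so the points $(h,\eta)$ and $(y_N,\eta)$ stay in a compact subset of $\cX^*$. On each cylinder, a $d_\eta$-closed form has a primitive bounded in terms of the form. Subtracting $d_\eta$ of cutoffs of these primitives, we see that every class $c$ has a representative of norm $\lesssim\|c\|_h$ which vanishes on the middle thirds. Up to isotopy, $y_N$ is obtained from $h$ by changing the conformal structure only in the middle thirds. Hence
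\begin{equation}\label{eq:twist}
\|c\|_{y_N}\lesssim\|c\|_h .
\end{equation}

\smallskip\noindent\emph{Step 2: a limit of coboundaries.}
By Theorem~\ref{thm:generic} we can choose $\tau=\tau_N$ with $|1-\tau N|\le1/N$ such that $x=n_\tau(h,\sigma a)$ is generic for almost every $\sigma$. Fix such a $\sigma\in I$. Put $X=S-\tau T+i\sigma$, and suppose that $|v|_r\le C|Xv|_s$ on $H^\infty_h(M)$. We express forms in the coframe $(a,b+\tau a)$.

Let $c$ be a class with exponent $-\lambda$ and $\|c\|_h=1$. Let $\omega$, with coefficients $(p,q)$, be its representative given by Lemma~\ref{lem:smooth} at $h$. Take $t_j\to\infty$ with $g_{t_j}x$ in a fixed compact subset of $\cX^*$. The same lemma at $g_{t_j}x$, together with \eqref{eq:interp}, gives representatives $\omega_j$ of $c$ whose first coefficients satisfy
\[
|p_j|_s\lesssim e^{(s-1)t_j}\|c\|_{g_{t_j}x}\to0 .
\]
Write $\omega-\omega_j=d_\eta v_j$. Since $Xv_j$ and $Tv_j$ lie in $C_0^\infty(M\setminus\Sigma)$, we have $v_j\in H^\infty_h(M)$. Moreover $Xv_j=p-p_j\to p$ in $H^s_h(M)$, so $\limsup|v_j|_r\lesssim C$.

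\smallskip\noindent\emph{Step 3: a lower bound for $C$.}
Choose $c'$ with $\|c'\|_h=1$ and $|\int c\wedge\overline{c'}|=1$. Let $\omega'$, with coefficients $(p',q')$, be its representative given by Lemma~\ref{lem:smooth} at $y_N$. In the frame $(S,T-NS)$ of $y_N$, the vector $S-\tau T$ has coordinates $(1-\tau N,-\tau)=O(1/N)$, and $T$ has coordinates $(N,1)$. Since $p'=\omega'(S-\tau T)$, inequality \eqref{eq:twist} gives $|p'|_0\lesssim1/N$ and $|p'|_1\lesssim1$. Hence $|p'|_{1-r}\lesssim N^{-r}$.

As $\omega'$ is closed, $Xq'=Tp'$, and so $\ip{p}{q'}=-\lim\ip{v_j}{Tp'}$. By interpolation, $|\ip{v}{Tp'}|\lesssim|v|_r|p'|_{1-r}$. Therefore
\[
1=|\ip{p}{q'}-\ip{q}{p'}|\lesssim(C+1)N^{-r}.
\]

\smallskip\noindent\emph{Step 4: category.}
For $k\in\N$ let $\ell_k(\theta)$ be the Lebesgue measure of
\[
\{\sigma\in[-k,k]:C_{r,s}(\theta,\sigma)\le k\}.
\]
Since $C_{r,s}$ is lower semicontinuous, $\ell_k$ is upper semicontinuous. The sets $I$ exhaust $\R$ up to a countable set. So by Step 3, $\ell_k$ tends to zero along the directions of $S-\tau_NT$, and these converge to the chosen rational direction. Thus each set $\{\ell_k<1/j\}$ is open and dense.

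Intersect these sets over all $j$ and $k$, and over a sequence of pairs $(r,s)$ tending to $(0,1+\lambda)$. For $\theta$ in the resulting dense $G_\delta$ set and almost every $\sigma$, we have $C_{r,s}(\theta,\sigma)=\infty$ for all $r>0$ and $s<1+\lambda$. Lemma~\ref{lem:HB} completes the proof.
\end{proof}

\end{document}
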